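\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\By}{\mathbf{y}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\co}{cost}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Counting by radical and by conductor]{Counting $abc$ triples by radical and elliptic curves by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of coprime solutions of $a+b=c$ with $\rad(abc)\le X$. We do the same for elliptic curves over $\bQ$ of conductor at most $X$ with given torsion subgroup, for eight of Mazur's groups, including all the non-cyclic ones. The results are unconditional and effective, and no restriction is placed on the height.
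\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\rad(m)$ for the product of the primes dividing a non-zero integer $m$, and let
\[
N_{abc}(X)=\#\{(a,b,c)\in\bZ_{>0}^3: a+b=c,\ \gcd(a,b)=1,\ \rad(abc)\le X\}.
\]
We shall determine the asymptotic behaviour of $N_{abc}(X)$, and use it to count elliptic curves by conductor. The triples with $c\le X^{1/3}$ already contribute $\gg X^{2/3}$. The difficulty is that the definition does not limit $c$, and the bound of Stewart and Yu \cite{SY} allows it to be as large as $\exp(X^{1/3})$.

Most earlier work counts the triples with $c\le Y$ and $\rad(abc)<c^\lambda$, for a fixed $\lambda$. An estimate of de Bruijn \cite{dB} gives the bound $O(Y^{2\lambda/3+\ep})$. Kane \cite{Kane} found the true exponent $\lambda-1$ when $2\le\lambda\le3$. Bernert, Browning, Lichtman and Ter\"av\"ainen \cite{BBLT} improved on the exponent $2\lambda/3$ when $9/11<\lambda\le2$. These results do not reach triples in which $c$ exceeds every power of the radical. Evertse's theorem on $S$-unit equations \cite{Ev} does, and gives $N_{abc}(X)\ll X^{1+\ep}$. Watkins \cite[\S5]{Wat} noted that the $abc$ conjecture predicts the upper bound $X^{2/3+\ep}$ for a count of this kind.

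For a finite group $G$, let $N_G(X)$ be the number of isomorphism classes of elliptic curves $E/\bQ$ of conductor at most $X$ with $E(\bQ)_{\mathrm{tors}}\cong G$. By Mazur's theorem \cite{Maz}, fifteen groups occur. With the naive height in place of the conductor, Harron and Snowden \cite{HS} found the order of magnitude in every case. For the conductor, Shankar, Shankar and Wang \cite{SSW} obtained asymptotics for families in which the $j$-invariant and the ratio of discriminant to conductor are restricted. Xiao \cite{Xiao} treated restricted families with a point of order two.

Two recent preprints are closely related to our subject. In \cite{Tors}, curves with given torsion are counted by minimal discriminant. The conductor ordering is also studied there, with the help of a moment hypothesis on the height. In \cite{Cond}, an asymptotic formula for the number of all elliptic curves of bounded conductor is deduced from Vojta's truncated height inequality, a proof of which has been announced by OpenAI. We use neither that inequality nor the $abc$ conjecture. We know of no earlier asymptotic formula for $N_{abc}(X)$, or for any $N_G(X)$, that is free of such input.

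\begin{theorem}\label{T1}
There is a number $\delta>0$ such that
\[
N_{abc}(X)=C X^{2/3}+O(X^{2/3-\delta}).
\]
\end{theorem}
The leading constant is
\[
C=\frac{\Gamma(1/3)^2}{2\,\Gamma(2/3)}\prod_p\Big(1-\frac1p\Big)\Big(1+\frac1p+\frac3{p^{4/3}}+\frac3{p^{5/3}}\Big).
\]

For elliptic curves we have the following, in which $(2,N)$ stands for $\bZ/2\bZ\times\bZ/N\bZ$ and $(N)$ for $\bZ/N\bZ$.

\begin{theorem}\label{T2}
Let $G$ and $n$ be as in the table
\[
\begin{array}{c|cccccccc}
G&(2,2)&(2,4)&(2,6)&(2,8)&(6)&(8)&(10)&(12)\\ \hline
n&3&4&6&10&4&6&8&10
\end{array}
\]
Then there are numbers $C_G>0$ and $\delta>0$ such that
\[
N_G(X)=C_GX^{2/n}+O(X^{2/n-\delta}).
\]
\end{theorem}
Here $n$ is the number of cusps of the associated modular curve. Our method does not cover the other seven groups.

Both theorems follow from a result on binary forms. Call $F=\prod_iF_i\in\bZ[u,v]$ \emph{admissible} if the $F_i$ are primitive, irreducible, pairwise non-proportional forms of degree at most two, and $F_1,F_2,F_3$ are linear. Let $\V(X)$ be the set of coprime pairs $\Bx=(u,v)\in\bZ^2$ with $F(\Bx)\ne0$ and $\rad F(\Bx)\le X$. Write $H(\Bx)=\max(|u|,|v|)$.

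\begin{theorem}\label{T3}
Let $F$ be admissible of degree $n$. There is a number $\delta>0$ with the following property. If $\Omega\subset\bZ^2$ is a residue class, to any modulus, which contains a coprime pair, then for $X>0$
\begin{equation}\label{asym}
\#(\V(X)\cap\Omega)=C_F(\Omega)X^{2/n}+O_F(X^{2/n-\delta}).
\end{equation}
Moreover, for $\Lambda\ge1$,
\begin{equation}\label{tail}
\#\{\Bx\in\V(X):H(\Bx)>\Lambda X^{1/n}\}\ll_F X^{2/n}(\Lambda^{-1/4}+X^{-\delta}).
\end{equation}
\end{theorem}
To describe the constant, let $A_F$ be the area of $\{|F|\le1\}\subset\bR^2$, and let $\Omega_p$ be the set of primitive vectors in the closure of $\Omega$ in $\bZ_p^2$. Then
\begin{equation}\label{const}
C_F(\Omega)=A_F\prod_p\int_{\Omega_p}p^{\frac2n\max(v_p(F(\By))-1,\,0)}\,d\By>0.
\end{equation}
By \eqref{tail}, a set of pairs which has density zero when ordered by height also has density zero when ordered by radical. All constants in this paper are effectively computable.

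The main term comes from a square-free sieve in the manner of Greaves \cite{Gre}. For heights up to a fixed power of $X$ we adapt the two devices of \cite{BBLT}, namely differencing and a lattice point count. The main new work concerns larger heights, a range which the $abc$ conjecture predicts to be empty for large $X$. There we freeze a set of primes dividing $F(\Bx)$ whose product is smaller than $X^{2/n}$ by a power of $X$. We then show that few points remain, uniformly in the frozen primes and in the height. Either a gap principle applies, or the part that has not been frozen is nearly a perfect power. In the second case, the presence of many points would produce an impossibly small linear form in two logarithms.

\section{Preliminaries: the square-free sieve and moderate heights}

In this section and the next, $F$ is a fixed admissible form of degree $n$. Implied constants may depend on $F$, on $\ep$ and on auxiliary parameters, but not on $X$ or $\Omega$. We write
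\[
Z=X^{1/n},\qquad \ell=\log Z,\qquad h=h(\Bx)=\log H(\Bx).
\]
For coprime $\Bx$ the values $F_i(\Bx)$ have bounded pairwise greatest common divisors. There is also an identity
\begin{equation}\label{lin}
b_1F_1+b_2F_2+b_3F_3=0
\end{equation}
with non-zero integers $b_i$. Stewart and Yu \cite{SY} proved that $\log c\ll R^{1/3}(\log R)^3$ for coprime positive integers with $a+b=c$ and $R=\rad(abc)$. Applying this to \eqref{lin} gives
\begin{equation}\label{SY}
h(\Bx)\ll X\qquad(\Bx\in\V(X)).
\end{equation}
In particular $\V(X)$ is finite, so we may always assume that $Z$ is large in terms of the parameters in use.

Put $\beta=1/(100n)$, and let $K\ge2$ be a constant to be chosen in Section \ref{large}. Define
\begin{align*}
N_1(X)&=\#\{\Bx\in\V(X)\cap\Omega: H(\Bx)\le Z^{1+\beta}\},\\
N_2(X)&=\#\{\Bx\in\V(X): Z^{1+\beta}<H(\Bx)\le Z^K\},\\
N_3(X)&=\#\{\Bx\in\V(X): H(\Bx)>Z^K\},
\end{align*}
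so that
\begin{equation}\label{split}
N_1(X)\le\#(\V(X)\cap\Omega)\le N_1(X)+N_2(X)+N_3(X).
\end{equation}
We need two standard facts.

\begin{lemma}\label{basic}
{\rm(a)} There are $O(Z^\ep)$ non-zero integers of size $Z^{O(1)}$ with a given radical.

{\rm(b)} A sublattice of $\bZ^2$ of index $\Delta$ contains $O(1+A/\Delta)$ coprime pairs in any symmetric convex body of area $A$.
\end{lemma}

\begin{proof}
For (a), note that for each $\eta>0$ the sum of $m^{-\eta}$ over positive $m$ with radical $r$ is $\prod_{p\mid r}(p^\eta-1)^{-1}\ll_\eta1$. For (b), if the lattice points in the body are collinear then at most two of them are coprime pairs. Otherwise, triangulating their convex hull shows that there are $O(A/\Delta)$ of them.
\end{proof}

\subsection{Points of small height}

The following lemma evaluates $N_1(X)$.

\begin{lemma}\label{small}
For $Z\le B\le Z^{1+\beta}$, the number of $\Bx\in\V(X)\cap\Omega$ with $H(\Bx)\le B$ is
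\[
C_F(\Omega)Z^2+O\big(Z^2(Z/B)^{1/4}\big).
\]
\end{lemma}

\begin{proof}
Let $s$ run over powerful numbers, and put $g(s)=s/\rad(s)$. If $s$ is the powerful part of $F(\Bx)$, then $\rad F(\Bx)=|F(\Bx)|/g(s)$. So the required number is $\sum_{s,d}\mu(d)M(s,d)$. Here $d$ runs over square-free integers coprime to $s$, and $M(s,d)$ counts the coprime $\Bx\in\Omega$ with
\[
H(\Bx)\le B,\qquad 0<|F(\Bx)|\le Xg(s),\qquad s\,\|\,F(\Bx),\qquad d^2\mid F(\Bx).
\]
The notation $s\,\|\,m$ means that $s\mid m$ and $\gcd(s,m/s)=1$. Put $D=Z^{1/10}$.

Consider first the terms with $sd^2>D$. Each $\Bx$ occurs in $O(Z^\ep)$ of them. If it occurs at all, then $F(\Bx)$ has a powerful divisor exceeding $D$, and hence a square divisor exceeding $D^{2/3}$. So $t^2\mid F_i(\Bx)$ for some $i$ and some $t$ with $D^{1/(3n)}\ll t\ll B$. For given $t$ and $i$, such $\Bx$ lie in $O(t^\ep)$ lattices of index $t^2$. By Lemma \ref{basic}(b), these terms contribute
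\[
\ll Z^\ep\big(B+B^2D^{-1/(3n)}\big)\ll Z^{2-\beta}.
\]

Now let $sd^2\le D$. The two divisibility conditions define at most $D^4$ residue classes. Let $\mathcal R_s\subset\bR^2$ be the region where $H\le B$ and $|F|\le Xg(s)$. It is semi-algebraic of bounded complexity. By Davenport's lemma \cite{Dav}, a residue class modulo $Q$ has $|\mathcal R_s|/Q^2+O(B/Q+1)$ points in it. Detecting coprimality by M\"obius inversion, we obtain
\[
M(s,d)=\varrho(s,d)|\mathcal R_s|+O(D^4B\log B),
\]
where $\varrho(s,d)$ is the measure of the set of $\By\in\prod_p\Omega_p$ satisfying the two divisibility conditions. There are $O(D)$ pairs $(s,d)$, so these errors total $O(Z^{2-\beta})$.

Since $F$ has simple roots, the part of $\{|F|\le Y\}$ on which $H>B$ has area $O(\min(Y^{2/n},YB^{2-n}))$. This is $O(Y^{2/n}(Y/B^n)^{1/12})$, so
\[
|\mathcal R_s|=A_FZ^2g(s)^{2/n}+O\big(Z^2g(s)^{3/4}(Z/B)^{1/4}\big).
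\]
We have $\varrho(s,d)\ll(sd^2)^{-19/20}$. The series $\sum_{s,d}(sd^2)^{-9/10}g(s)^{3/4}$ converges, since its Euler factors are $1+O(p^{-21/20})$. Hence the error in $|\mathcal R_s|$ contributes $O(Z^2(Z/B)^{1/4})$, and the main term may be extended to all $s,d$ with an error $O(Z^2D^{-1/20})$. Finally, $A_F\sum_{s,d}\mu(d)\varrho(s,d)g(s)^{2/n}$ factors as the product \eqref{const}. The product is positive because each integral is at least the measure of $\Omega_p$.
\end{proof}

\subsection{Cost and weight}

For a place $\nu$ of $\bQ$ and non-zero vectors $\Bx,\By$ over $\overline{\bQ}_\nu$, let
\[
d_\nu(\Bx,\By)=\frac{|\det(\Bx,\By)|_\nu}{\|\Bx\|_\nu\|\By\|_\nu},
\]
where $\|\cdot\|_\nu$ is the maximum norm. We write $O_\nu(1)$ for a bounded quantity which vanishes for all $\nu$ outside a finite set depending only on $F$.

For $\Bx\in\V(X)$ with $h>0$, let $S(\Bx)$ consist of $\infty$ and the primes dividing $F(\Bx)$. Put
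\[
e_p=v_p(F(\Bx)),\qquad\lambda_p=e_p\log p,\qquad\lambda_\infty=\max\big(0,\,nh-\log|F(\Bx)|\big).
\]
For $\nu\in S(\Bx)$, let $\theta_\nu\in\mathbb P^1(\overline{\bQ}_\nu)$ be a root of $F$ nearest to $\Bx$. As the roots are distinct,
\begin{equation}\label{near}
\log d_\nu(\Bx,\theta_\nu)=-\lambda_\nu+O_\nu(1),\qquad \log d_\nu(\Bx,\theta)=O_\nu(1)
\end{equation}
for every other root $\theta$. Let $S_i$ be the set of $\nu\in S(\Bx)$ for which $\theta_\nu$ is a root of $F_i$. These sets partition $S(\Bx)$. By \eqref{near}, $F_i(\Bx)$ is $\prod_{p\in S_i}p^{e_p}$ times a rational number of bounded height.

Define the \emph{cost} and the \emph{weight} of a place by
\[
\co(p)=\frac{\log p}{\ell},\qquad\co(\infty)=0,\qquad\wt(\nu)=\frac{\lambda_\nu}{h},
\]
and extend both additively to sets of places. The definition of $\V(X)$ and the product formula give
\begin{equation}\label{totals}
\co(S(\Bx))\le n,\qquad\wt(S_i)=\deg F_i+O(1/h).
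\end{equation}
A \emph{block} is either a set $S_i$ with $F_i$ quadratic, or a set $S_i\cup S_j$ with $F_i,F_j$ linear and $i\ne j$. Every block has weight $2+O(1/h)$. Given $0<\tau<1$, we call $\Bx$ \emph{balanced} if every block has cost greater than $2-\tau/n$.

\begin{lemma}\label{bal}
If $\Bx$ is balanced then $\co(S_i)\le1+\tau$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
There are at least two linear factors other than $F_i$. Averaging over pairs of them, and adding the quadratic factors, we see that $S(\Bx)\setminus S_i$ has cost at least $(n-1)(1-\tau/(2n))$. Now use \eqref{totals}.
\end{proof}

\subsection{Points of moderate height}

The two cases at the end of the next proof are variants of the Fourier and geometry of numbers bounds of \cite{BBLT}.

\begin{lemma}\label{moderate}
For every $K\ge2$ there is $\delta>0$ such that $N_2(X)\ll Z^{2-\delta}$.
\end{lemma}

\begin{proof}
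Put $J=\lceil20K/\beta\rceil$, $\alpha=\beta/(20J)$ and $\tau=\alpha/8$.

Suppose that $\Bx$ is not balanced. By Lemma \ref{basic}(a), the values at $\Bx$ of the forms in some block can be chosen in $O(Z^{2-\tau/n+\ep})$ ways. The values of two linear forms determine $\Bx$. An irreducible quadratic form takes a given value at $O(Z^\ep)$ points of height at most $Z^K$. So these points contribute $O(Z^{2-\tau/n+\ep})$.

For balanced $\Bx$ we have $\rad F_i(\Bx)\le Y$ for $i\le3$, where $Y\asymp Z^{1+\tau}$. Let $y_{ij}$ be the product of the primes whose exponent in $F_i(\Bx)$ is exactly $j$.

\emph{Case 1: $y_{ij}\ge Z^\alpha$ for some $i\le3$ and some $j$ with $2\le j\le J$.} We may take $i=1$, fix $j$, and restrict $y=y_{1j}$ to a range $U\le y<2U$ with $U\ge Z^\alpha$. Write $F_1(\Bx)=ay^j$. By Lemma \ref{basic}(a), $a$ lies in a set $\mathcal A$ of $O(YZ^\ep/U)$ non-zero integers of size $O(Z^K)$. Likewise $F_2(\Bx)$ and $F_3(\Bx)$ lie in a set $\mathcal B$ of $O(YZ^\ep)$ such integers. By \eqref{lin}, it suffices to bound the number $\mathcal N$ of solutions of
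\[
b_1ay^j+b_2f+b_3g=0\qquad(a\in\mathcal A,\quad f,g\in\mathcal B,\quad U\le y<2U).
\]
By Cauchy's inequality, $\mathcal N^2$ is at most $|\mathcal A||\mathcal B|$ times the number of pairs of solutions with the same $a$ and $f$. There are $\mathcal N$ pairs with $y=y'$. The other pairs satisfy
\[
b_1a(y^j-y'^j)=b_3(g'-g)\ne0.
\]
Given $g$ and $g'$, the divisor bound leaves $O(Z^\ep)$ choices for $a$ and $y-y'$. As $j\ge2$, there are then $O(1)$ choices for $y$, and $f$ is determined. Thus $\mathcal N^2\ll|\mathcal A||\mathcal B|(\mathcal N+|\mathcal B|^2Z^\ep)$. It follows that
\[
\mathcal N\ll Y^2U^{-1/2}Z^\ep\ll Z^{2-\alpha/4+\ep}.
\]

\emph{Case 2: all these $y_{ij}$ are less than $Z^\alpha$.} Let $s_i$ be the powerful part of $F_i(\Bx)$. Then
\[
\rad(s_i)\le Z^{J\alpha}|F_i(\Bx)|^{1/J}\ll Z^{\beta/10},
\]
so there are $O(Z^{3\beta/10+\ep})$ possible triples $(s_1,s_2,s_3)$. Fix one, with $s_1$ the largest, say. Since $|F_i(\Bx)|\le s_iY$, we have $s_1\gg H(\Bx)/Y\gg Z^{\beta-\tau}$. The conditions $s_i\mid F_i(\Bx)$ define a lattice of index at least $\operatorname{lcm}(s_1,s_2,s_3)\gg s_1s_2s_3$. The parallelogram $|F_2|\le s_2Y$, $|F_3|\le s_3Y$ has area $O(s_2s_3Y^2)$. By Lemma \ref{basic}(b), it contains $O(1+Y^2/s_1)$ of our points. This case therefore contributes $O(Z^{2+3\tau-7\beta/10+\ep})$, which is acceptable since $\tau<\beta/100$.
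\end{proof}

\section{Large heights: a gap principle and two logarithms}\label{large}

In this section we identify $\Bx$ with $-\Bx$, and consider only $\Bx\in\V(X)$ with $h(\Bx)\ge\ell$. For $z\in\bQ^\times$, we write $h(z)$ for the logarithmic height.

\subsection{The gap principle}

We sort points into approximation classes, as is usual for Thue--Mahler equations; compare \cite{Ev}. Every set $S(\Bx)$ has at most $\omega$ elements, for some $\omega\ll\ell/\log\ell$.

\begin{lemma}\label{classes}
Let $0<\rho\le1$ and $\kappa\ge0$. The pairs $(\Bx,S)$ with $S\subset S(\Bx)$ and $\co(S)\le\kappa$ can be divided into $O(Z^{\kappa+\ep})$ classes with the following properties. Within a class, the set $S$ and the roots $\theta_\nu$ for $\nu\in S$ are fixed. Further, there is a number $h_0\ge\ell$ such that every member satisfies
\[
h_0\le h\le(1+\rho)h_0,\qquad\sum_{\nu\in S}(\lambda_\nu-\lambda_\nu^*)\le\rho h_0,
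\]
where $\lambda_\nu^*$ is the minimum of $\lambda_\nu$ over the class.
\end{lemma}

\begin{proof}
There are at most $2Z^\kappa$ sets $S$, and at most $n^\omega$ choices of roots. By \eqref{SY}, $O(\ell)$ values of $h_0$ suffice. Finally we fix the non-negative integers $\lfloor\omega\lambda_\nu/(\rho h_0)\rfloor$ for $\nu\in S$. Their sum is $O(\omega/\rho)$, so they can be chosen in $2^{O(\omega/\rho)}\ll Z^\ep$ ways.
\end{proof}

By \eqref{near}, any two members of a class satisfy
\begin{equation}\label{close}
\log d_\nu(\Bx,\Bx')\le-\lambda_\nu^*+O_\nu(1)\qquad(\nu\in S).
\end{equation}

\begin{lemma}\label{gap}
Let $0<\sigma\le1$. The number of $\Bx$ for which some $S\subset S(\Bx)$ has $\co(S)\le\kappa$ and $\wt(S)\ge2+\sigma$ is $O(Z^{\kappa+\ep})$.
\end{lemma}

\begin{proof}
Take $\rho=\sigma/4$ in Lemma \ref{classes}. If a class contained two such points, the product formula and \eqref{close} would give
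\[
2(1+\rho)h_0\ge h(\Bx)+h(\Bx')=-\sum_\nu\log d_\nu(\Bx,\Bx')\ge(2+\sigma-\rho)h_0-O(1).
\]
This is false for large $Z$.
\end{proof}

\subsection{Points which give nearly perfect powers}

We need a bound for a linear form in two logarithms of numbers close to $1$. Bounds of this type go back to Shorey \cite{Sho}, and Bugeaud \cite{Bug} proved $m$-adic versions. We must treat archimedean and finite places together, so we give a proof, by the method of Thue and Siegel.

\begin{lemma}\label{twologs}
Let $m,D,J$ be positive integers with $4\le D\le m$, and let $\eta,\xi\in\bQ^\times$ with $\eta\ne1$. Let $T$ be a finite set of places. Suppose that for each $\nu\in T$ there is $\mu_\nu>0$ with
\[
|\xi\eta^{-m}-1|_\nu\le\exp(-\mu_\nu),\qquad|\eta-1|_\nu\le\exp\Big(-\frac{4\mu_\nu}{DJ}\Big).
\]
Then, with an absolute implied constant,
\[
\sum_{\nu\in T}\mu_\nu\le Dh(\eta)+Jh(\xi)+O(mJ).
\]
\end{lemma}

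\begin{proof}
Put $M=DJ$ and $N=\lfloor3M/4\rfloor$. For integers $a_{ij}$ with $0\le i<D$ and $0\le j<J$, set
\[
A_k(x,y)=\sum_{i,j}a_{ij}\binom{i+mj}{k}x^iy^j,\qquad f_j(x)=x^{mj}\sum_ia_{ij}x^i.
\]
For any constant $z$ we have
\begin{equation}\label{deriv}
A_k(x,zx^m)=\frac{x^k}{k!}\frac{d^k}{dx^k}\sum_jz^jf_j(x).
\end{equation}
The binomial coefficients are at most $2^{mJ}$. By Siegel's lemma we can choose the $a_{ij}$, not all zero and of size at most $(M2^{mJ})^3$, so that $A_k(1,1)=0$ for $0\le k<N$. The coefficients of every $A_k$ then have size $\exp(O(mJ))$.

Suppose that $r\le J$ of the $f_j$ are non-zero. They are linearly independent because $D\le m$, so their Wronskian $W$ is non-zero. Each $x^kf_j^{(k)}(x)$ is $x^{mj}$ times a polynomial of degree less than $D$. Hence $W$ has at most $r(D-1)$ non-zero roots, counted with multiplicity.

The polynomial $\sum_jf_j$ vanishes to order at least $N$ at $1$. Let $k$ be the order of the non-zero polynomial $\sum_j(\xi\eta^{-m})^jf_j$ at $\eta$. Then $W$ has order at least $N-r+1$ at $1$, and at least $k-r+1$ at $\eta$. Therefore $N+k-2r+2\le r(D-1)$, which gives
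\[
N-k\ge2N-M-J+2\ge M/2-J\ge M/4.
\]
By \eqref{deriv}, the number $\zeta=A_k(\eta,\xi)$ is non-zero, and $A_k(x,x^m)$ is divisible by $(x-1)^{N-k}$.

For a prime $\nu\in T$, both $\eta$ and $\xi$ are $\nu$-adic units. The hypotheses show that $\zeta-A_k(\eta,\eta^m)$ and $A_k(\eta,\eta^m)$ each have absolute value at most $\exp(-\mu_\nu)$. So $|\zeta|_\nu\le\exp(-\mu_\nu)$. For a prime $\nu\notin T$ we use the trivial bound
\[
|\zeta|_\nu\le\max(1,|\eta|_\nu)^D\max(1,|\xi|_\nu)^J.
\]
The same bounds hold at $\infty$ up to a factor $\exp(O(mJ))$; here we note that $|\eta|\le2$ and $|\xi|\le2^{m+1}$ if $\infty\in T$. The product formula for $\zeta$ finishes the proof.
\end{proof}

By a \emph{frame} for $\Bx$ of type $(\kappa,\gamma)$ we mean a set $S\subset S(\Bx)$ and distinct indices $i,j,k$ such that $F_j$ and $F_k$ are linear, and
\[
\co(S)\le\kappa,\qquad\wt(S\cap S_i)\ge\gamma.
\]
The primes in $(S_j\cup S_k)\setminus S$ are called the \emph{free} primes of the frame. The next lemma is the key step. It is important that $\sigma$ does not depend on $q$.

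\begin{lemma}\label{key}
Let $\gamma,\ep\in(0,1]$. There is $\sigma\in(0,1/100]$ such that for every positive integer $q$ the following holds for all sufficiently large $K$. The number of $\Bx$ with $h\ge K\ell$ which have a frame of type $(\kappa,\gamma)$ satisfying
\begin{equation}\label{approx}
\sum_{p\ \mathrm{free}}|q\wt(p)-n_p\co(p)|\le\sigma,
\end{equation}
for some integers $n_p\ge0$, is $O(Z^{\kappa+2\ep})$.
\end{lemma}

\begin{proof}
Put
\[
L=\Big\lceil\frac{n+23}{\ep}\Big\rceil,\qquad a=\Big\lceil\frac{100L}{\gamma}\Big\rceil,\qquad\sigma=\frac{\gamma}{100aL},\qquad\rho=\frac\sigma q.
\]
Fix $i,j,k$ and a class from Lemma \ref{classes}. Let $\mathcal C$ be the set of points in the class for which $(S,i,j,k)$ is a frame as in the statement, and choose integers $n_p$ for each of them. It suffices to show that $|\mathcal C|\le Z^\ep$ for large $Z$. Suppose not. Note that $h_0\ge K\ell/2$.

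\emph{Step 1: factorization.} For $\Bx\in\mathcal C$ put
\[
t(\Bx)=\frac{F_j(\Bx)}{F_k(\Bx)},\qquad\eta(\Bx)=\prod_{p\in S_j\setminus S}p^{n_p}\prod_{p\in S_k\setminus S}p^{-n_p},\qquad m=\Big\lfloor\frac{h_0}{q\ell}\Big\rfloor.
\]
By \eqref{totals} and \eqref{approx} we have $\sum n_p\log p\le3q\ell$, so $h(\eta(\Bx))\le3q\ell$. Multiply \eqref{approx} by $h/q$, and use $|h/(q\ell)-m|\le\rho h_0/(q\ell)+1$. This gives
\[
\sum_{p\ \mathrm{free}}|e_p-mn_p|\log p\le5\rho h_0+3q\ell.
\]
Let $t_0$ be the product of $\exp(\lambda_p^*)$ over the primes $p\in S\cap S_j$, divided by the same product over $S\cap S_k$. It is a rational number depending only on the class. For large $K$ we obtain
\begin{equation}\label{fact}
t(\Bx)=t_0\,\eta(\Bx)^m\,\xi(\Bx)^{-1},\qquad h(\xi(\Bx))\le7\rho h_0,
\end{equation}
with $\xi(\Bx)\in\bQ^\times$.

\emph{Step 2: congruences.} The number $t(\Bx')/t(\Bx)-1$ is a constant multiple of $\det(\Bx,\Bx')/(F_j(\Bx)F_k(\Bx'))$. For $\nu\in S\cap S_i$, the root $\theta_\nu$ is not a root of $F_jF_k$. So \eqref{near} and \eqref{close} give numbers $\mu_\nu=\lambda_\nu^*+O_\nu(1)$ such that, whenever $\mu_\nu>0$,
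\begin{equation}\label{cong}
\Big|\prod_{r=1}^L\frac{t(\Bx_r')}{t(\Bx_r)}-1\Big|_\nu\le\exp(-\mu_\nu)\qquad\text{for all }\Bx_r,\Bx_r'\in\mathcal C.
\end{equation}
Let $T$ be the set of $\nu\in S\cap S_i$ with $\mu_\nu>0$. Then
\begin{equation}\label{musum}
\gamma h_0/2\le\sum_{\nu\in T}\mu_\nu\le5h_0.
\end{equation}
The map $\eta$ is injective on $\mathcal C$. Indeed, if $\eta(\Bx)=\eta(\Bx')$, then $z=t(\Bx')/t(\Bx)$ has height at most $14\rho h_0\le0.14\gamma h_0$ by \eqref{fact}. If $z\ne1$, the product formula and \eqref{cong} give $\sum_T\mu_\nu\le h(z)+\log2$, contrary to \eqref{musum}. So $z=1$, and $\Bx=\pm\Bx'$.

\emph{Step 3: many products.} We use a product set argument like that of \cite{BKS}. Each $\eta(\Bx)$ involves at most $\omega$ primes. Colour the primes red or blue at random. For some colouring, at least $2^{-\omega}Z^\ep$ of the numbers $\eta(\Bx)$ have only red primes in the numerator and only blue primes in the denominator. There is no cancellation in a product of $L$ such numbers. By the divisor bound, each value of the product therefore arises in $Z^{o(1)}$ ways. Hence there are at least $Z^{L\ep-1}\ge Z^{n+22}$ distinct products $\eta(\Bx_1)\cdots\eta(\Bx_L)$. They are positive, have height at most $3Lq\ell$, and are units at the primes of $T$.

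\emph{Step 4: the box principle.} Put $J=aq$ and $D=\lceil h_0/(J\ell)\rceil$. For large $K$ we have $4\le D\le m$ and $D\le2h_0/(J\ell)$. For each prime $p\in T$, sort the products by their residue modulo the least power of $p$ that is at least $\exp(4\mu_p/(DJ))$. If $\infty\in T$, also sort their logarithms into intervals of length $\frac12\exp(-4\mu_\infty/(DJ))$. By \eqref{musum}, the number of boxes is
\[
\ll\ell\,\exp\Big(\frac{20h_0}{DJ}\Big)\prod_{p\in T}p\le\ell Z^{20+n}.
\]
So two distinct products lie in the same box. Let $\eta=\prod_r\eta(\Bx_r)/\eta(\Bx_r')\ne1$ be their quotient, and put $\xi=\prod_r\xi(\Bx_r)/\xi(\Bx_r')$. By \eqref{fact} we have $\xi\eta^{-m}=\prod_rt(\Bx_r')/t(\Bx_r)$. By \eqref{cong} and the choice of boxes, the hypotheses of Lemma \ref{twologs} hold. Since $h(\eta)\le6Lq\ell$ and $h(\xi)\le14L\rho h_0$, that lemma gives
\[
\frac{\gamma h_0}2\le\frac{12L}{a}h_0+14aL\sigma h_0+O\Big(\frac{ah_0}{\ell}\Big)\le0.26\gamma h_0+O\Big(\frac{ah_0}{\ell}\Big).
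\]
This is a contradiction for large $Z$.
\end{proof}

If nearly all the free weight is carried by a bounded number of primes, then \eqref{approx} follows from Dirichlet's theorem. This way of reducing to two logarithms is due to Bombieri \cite{Bom}; see also \cite{BC}.

\begin{lemma}\label{few}
Let $\gamma,\ep\in(0,1]$. There is $\sigma'\in(0,1]$ such that the following holds for all sufficiently large $K$. The number of $\Bx$ with $h\ge K\ell$ which have a frame of type $(\kappa,\gamma)$, in which the free primes of cost at most $\ep$ have total weight at most $\sigma'$, is $O(Z^{\kappa+2\ep})$.
\end{lemma}

\begin{proof}
Take $\sigma$ from Lemma \ref{key}, and put $Q=\lceil2n/\sigma\rceil^{\lceil n/\ep\rceil}$ and $\sigma'=\sigma/(2Q)$. At most $n/\ep$ free primes have cost greater than $\ep$. By Dirichlet's theorem there are integers $1\le q\le Q$ and $n_p\ge0$ such that
\[
\Big|q\,\frac{\wt(p)}{\co(p)}-n_p\Big|\le\frac{\sigma}{2n}
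\]
for all these primes. Put $n_p=0$ for the other free primes. The sum in \eqref{approx} is then at most $\sigma/2+Q\sigma'=\sigma$. Apply Lemma \ref{key} for each $q\le Q$.
\end{proof}

\subsection{The bound for $N_3(X)$}

\begin{lemma}\label{N3}
There are $K\ge2$ and $\delta>0$ such that $N_3(X)\ll Z^{2-\delta}$.
\end{lemma}

\begin{proof}
Let $\sigma_0$ be the number $\sigma$ given by Lemma \ref{key} for $(\gamma,\ep)=(1/2,1/4)$. For the rest of the proof fix
\[
\tau=\sigma_0/300,\qquad\ep=\tau/(10n).
\]
Let $\sigma_1$ be the number $\sigma'$ given by Lemma \ref{few} for $\gamma=1/2$ and this $\ep$. We take $K$ large enough for the finitely many applications of Lemmas \ref{key} and \ref{few} below.

Call a place \emph{cheap} if its cost is at most $\ep$. A set $U\subset S(\Bx)$ of cheap places can be split into at most $2n/\ep$ parts, each of cost at most $2\ep$. Hence $U$ has a subset $U'$ with
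\begin{equation}\label{cheap}
\co(U')\le2\ep,\qquad\wt(U')\ge\frac{\ep}{2n}\wt(U).
\end{equation}

\emph{Case 1: $\Bx$ is not balanced.} Some block $W$ has cost at most $2-10\ep$. Choose $i$ with $S_i\subset W$, and two linear factors $F_j,F_k$ other than $F_i$. Then $(W,i,j,k)$ is a frame of type $(2-10\ep,1/2)$. Let $U$ be the set of cheap places in $S(\Bx)\setminus W$. The points with $\wt(U)\le\sigma_1$ number $O(Z^{2-8\ep})$, by Lemma \ref{few}. For the others, $W\cup U'$ has cost at most $2-8\ep$ and weight at least $2+\ep\sigma_1/(3n)$. They number $O(Z^{2-7\ep})$, by Lemma \ref{gap}.

From now on $\Bx$ is balanced, so that $\co(S_i)\le1+\tau$ for $i\le3$, by Lemma \ref{bal}.

\emph{Case 2: at least two of $S_1,S_2,S_3$ contain a prime of cost at least $4\tau$.} If the cheap places in $S_1\cup S_2\cup S_3$ have total weight at most $\sigma_1$, apply Lemma \ref{few} to the frame $(S_1,1,2,3)$. This gives $O(Z^{1+\tau+2\ep})$ points.

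Otherwise, by \eqref{cheap}, some $S_i$ with $i\le3$ has a subset $U'$ of cost at most $2\ep$ and weight at least $\gamma'=\ep\sigma_1/(6n)$. Write $\{i,j,k\}=\{1,2,3\}$, and let $S$ consist of $U'$ and all the cheap places in $S_j\cup S_k$. At least one prime of $S_j\cup S_k$ has cost at least $4\tau$, and it is not cheap. So we have a frame of type $(2-2\tau+2\ep,\gamma')$ with no cheap free primes. Lemma \ref{few}, now with $\gamma=\gamma'$, gives $O(Z^{2-2\tau+4\ep})$ points.

\emph{Case 3: the remaining points.} We can write $\{i,j,k\}=\{1,2,3\}$ so that every place in $V=S_j\cup S_k$ has cost less than $4\tau$. We have
\[
2-\tau<\co(V)\le2+2\tau,\qquad\wt(V)-\co(V)\ge-3\tau.
\]
If $\sum_{\nu\in V}|\wt(\nu)-\co(\nu)|\le\sigma_0$, apply Lemma \ref{key} to the frame $(S_i,i,j,k)$, with $q=1$ and every $n_p=1$. This gives $O(Z^{3/2+\tau})$ points.

Otherwise, let $V^+$ be the set of $\nu\in V$ with $\wt(\nu)>\co(\nu)$. Then
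\[
\wt(V^+)-\co(V^+)\ge\tfrac12(\sigma_0-3\tau)\ge148\tau.
\]
Define $f:V\to[0,1]$ to be $\alpha+\frac14$ on $V^+$ and $\alpha$ elsewhere. Here $\alpha$ is determined by $\sum f(\nu)\co(\nu)=1-20\tau$, and the bounds for $\co(V)$ show that $0\le\alpha\le\frac12$. Then
\[
\sum_{\nu\in V}f(\nu)\wt(\nu)\ge1-20\tau-3\alpha\tau+37\tau\ge1+15\tau.
\]
List the places of $V$ in decreasing order of $\wt(\nu)/\co(\nu)$, with $\infty$ first if it belongs to $V$. Let $U$ be the shortest initial segment of cost at least $1-20\tau$, so that $\co(U)\le1-16\tau$. Among all functions $f:V\to[0,1]$ with $\sum f(\nu)\co(\nu)=1-20\tau$, the sum $\sum f(\nu)\wt(\nu)$ is maximized by filling the places in this order. Hence $\wt(U)\ge1+15\tau$. So $S_i\cup U$ has cost at most $2-15\tau$ and weight at least $2+\tau$. Lemma \ref{gap} gives $O(Z^{2-15\tau+\ep})$ points.

In every case the number of points is $O(Z^{2-\ep})$.
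\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $K$ as in Lemma \ref{N3}. Then \eqref{asym} follows from \eqref{split}, Lemma \ref{small} with $B=Z^{1+\beta}$, and Lemmas \ref{moderate} and \ref{N3}. For $\Lambda\le Z^\beta$, we obtain \eqref{tail} by comparing \eqref{asym} with Lemma \ref{small} for $B=\Lambda Z$ and $\Omega=\bZ^2$. For larger $\Lambda$, the left side of \eqref{tail} is at most $N_2(X)+N_3(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $F=uv(u+v)$ and $\Omega=\bZ^2$. The lines $F=0$ cut the plane into six sectors, which are permuted transitively by the automorphisms of $|F|$ in $\mathrm{GL}_2(\bZ)$. So $\#\V(X)=6N_{abc}(X)$, and
\[
\frac{A_F}6=\frac12\int_0^1\big(x(1-x)\big)^{-2/3}\,dx=\frac{\Gamma(1/3)^2}{2\,\Gamma(2/3)}.
\]
The primitive $\By\in\bZ_p^2$ with $v_p(F(\By))=k$ have measure $(1-1/p)(1-2/p)$ if $k=0$, and $3(1-1/p)^2p^{-k}$ if $k\ge1$. Summing the geometric series in \eqref{const} gives the stated Euler factor.
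\end{proof}

\section{Counting elliptic curves by conductor}

In the families that we need, the conductor is the radical of an admissible form, up to local factors. These factors are controlled by the following lemma.

\begin{lemma}\label{local}
Let $E_\By$ be a Weierstrass equation whose coefficients are polynomials in $\By\in\bZ_p^2$ over $\bZ_p$. Suppose that its invariants $c_4$ and $c_6$ are non-zero at every primitive zero of its discriminant $\Delta$. Then there is $a\ge1$ such that, for primitive $\By$ with $\Delta(\By)\ne0$, the conductor exponent of $E_\By$ depends only on $\By$ modulo $p^a$.
\end{lemma}

\begin{proof}
By compactness, it suffices to show that the exponent is constant, where defined, near each primitive $\By_0$. If $\Delta(\By_0)\ne0$, this follows from Tate's algorithm \cite[IV.9]{Sil}, which uses the coefficients only to finite precision. If $\Delta(\By_0)=0$, then nearby curves have non-integral $j$-invariant. Each is therefore the quadratic twist of a Tate curve by $-c_4/c_6$; see \cite[V.5]{Sil}. The conductor exponent of such a twist depends only on the square class of $-c_4/c_6$, and this is constant near $\By_0$.
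\end{proof}

\subsection{The groups of order at least six}

Let $G$ be a group in Theorem \ref{T2} other than $(2,2)$. The pairs consisting of an elliptic curve over $\bQ$ and an embedding $G\to E(\bQ)$ are classified by the rational points of a fine moduli space. This space is the complement of the cusps in $\mathbb P^1$. In Kubert's parametrizations \cite[Table 3]{Kub}, with a rescaling for $(2,4)$, the cusps are $\infty$ and the roots of the following polynomials.
\[
\begin{array}{c|l}
(2,4)&t(t-1)(t+1)\\
(2,6)&(t-1)(t-5)(t-9)(t-3)(t+3)\\
(2,8)&t(2t+1)(4t+1)(8t^2-1)(8t^2+4t+1)(8t^2+8t+1)\\
(6)&t(t+1)(9t+1)\\
(8)&t(t-1)(2t-1)(8t^2-8t+1)\\
(10)&t(t-1)(2t-1)(4t^2-2t-1)(t^2-3t+1)\\
(12)&t(t-1)(2t-1)(2t^2-2t+1)(3t^2-3t+1)(6t^2-6t+1)
\end{array}
\]
Thus the primitive square-free form $F$ vanishing at the cusps is admissible, and its degree is the number $n$ in Theorem \ref{T2}.

By \cite[\S3]{HS}, the universal curve is semistable. Its fibre at $t=u/v$ can be written as
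\[
E_\Bx:\ y^2=x^3+A(\Bx)x+B(\Bx),
\]
where $A,B\in\bZ[u,v]$ are coprime forms of degrees $4k$ and $6k$ for some $k$. The form $4A^3+27B^2$ has the same zeros as $F$. For all primes $p$ outside a finite set, and all coprime $\Bx$, the curve $E_\Bx$ has multiplicative reduction if $p\mid F(\Bx)$ and good reduction otherwise. Lemma \ref{local} applies at the remaining primes. So there is a modulus $M$ such that, on each class $\Omega$ modulo $M$, the conductor of $E_\Bx$ equals $\chi_\Omega\rad F(\Bx)$ for a constant $\chi_\Omega>0$. By Theorem \ref{T3}, the number of coprime $\Bx$ for which $E_\Bx$ has conductor at most $X$ is
\[
X^{2/n}\sum_\Omega\chi_\Omega^{-2/n}C_F(\Omega)+O(X^{2/n-\delta}),
\]
where $\Omega$ runs over the classes containing coprime pairs.

Since $\operatorname{Aut}_\bQ(E)=\{\pm1\}$, a curve with torsion subgroup $G$ comes from exactly $|\operatorname{Aut}G|/2$ values of $t$, and hence from $|\operatorname{Aut}G|$ pairs $\Bx$. A curve with a larger torsion subgroup $G'$ comes from $O(1)$ pairs. By Mazur's theorem, $G'$ also appears in the table above, and it has a larger value of $n$. The estimate just proved, applied to $G'$, shows that these curves can be absorbed into the error term. This proves Theorem \ref{T2} for $G$.

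\subsection{Full two-torsion}

Let $F=uv(u+v)$. For square-free $d>0$ and coprime $\Bx=(u,v)$ with $F(\Bx)\ne0$, consider
\[
E_{d,\Bx}:\ y^2=x(x-du)(x+dv).
\]
Every curve with full rational two-torsion comes from exactly six pairs $(d,\Bx)$, one for each ordering of its points of order two. Let $P_d(X)$ be the number of $\Bx$ for which $E_{d,\Bx}$ has conductor at most $X$.

At an odd prime $p$, the conductor exponent is $2$ if $p\mid d$. If $p\nmid d$, it is $1$ or $0$ according as $p$ divides $F(\Bx)$ or not. At $p=2$ we apply Lemma \ref{local} once for each square class of $d$ in $\bQ_2$. We find an absolute constant $a$ such that, on each class modulo $2^ad$, the conductor is $\chi\rad F(\Bx)$ for a constant $\chi\ge1/2$. There are $O(d^2)$ classes, and \eqref{asym} is uniform in the class. Hence
\begin{equation}\label{twist}
P_d(X)=c_dX^{2/3}+O(d^2X^{2/3-\delta}),\qquad c_d>0.
\end{equation}

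To deal with large $d$, write $d=d_1d_2$ with $d_1=\gcd(d,F(\Bx))$. The conductor is $\gg d_1d_2^2\rad F(\Bx)$. Restrict to dyadic ranges $d_1\asymp D_1$ and $d_2\asymp D_2$. There are $O(D_2)$ choices for $d_2$. By Theorem \ref{T3} there are $O((X/(D_1D_2^2))^{2/3})$ choices for $\Bx$. There are then $O(X^\ep)$ choices for the divisor $d_1$ of $\rad F(\Bx)$. Summing over the ranges gives
\begin{equation}\label{dtail}
\sum_{d>D}P_d(X)\ll X^{2/3+\ep}D^{-1/3}.
\end{equation}
Comparing \eqref{twist} with \eqref{dtail} at $X=D^{4/\delta}$ shows that $\sum_{D<d\le2D}c_d\ll D^{-1/4}$. In particular $\sum_dc_d$ converges. Now use \eqref{twist} for $d\le X^{\delta/4}$, and \eqref{dtail} for larger $d$. We obtain
\[
\sum_dP_d(X)=X^{2/3}\sum_dc_d+O(X^{2/3-\delta/20}).
\]
By the previous subsection, there are $O(X^{1/2})$ curves of conductor at most $X$ with torsion subgroup $(2,4)$, $(2,6)$ or $(2,8)$. Theorem \ref{T2} therefore holds for $G=(2,2)$, with $C_G=\frac16\sum_dc_d$, and its proof is complete.

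\end{document}
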